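# Exact matrix completion from O(μrn log n) entries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that nuclear norm minimization recovers a μ-incoherent n×n matrix of rank r from O(μrn log n) random entries. This matches the lower bound of Candès and Tao up to an absolute constant, with no assumption on the rank, the condition number or the joint incoherence. We also show that every rank-r matrix is recovered from O(rn log n) entries sampled according to its leverage scores. The proof builds a dual certificate from a recursion that resembles Zhong's leave-one-out iteration.

## 1. The problem and the results

Let $M\in\mathbb R^{n_1\times n_2}$ have rank $r\ge1$ and compact singular value decomposition $U\Sigma V^\top$. Put $n=n_1+n_2$. The *leverage scores* of $M$ are
$$\ell_i=\|U^\top \mathbf e_i\|_2^2,\qquad \ell'_j=\|V^\top \mathbf e_j\|_2^2 .$$
The matrix is *μ-incoherent* if $\ell_i\le\mu r/n_1$ and $\ell'_j\le \mu r/n_2$ for all $i,j$. We say that a set $\Omega$ of entries *recovers* $M$ if $M$ is the unique solution of
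$$\min\|X\|_*\quad\text{subject to}\quad X_{ij}=M_{ij}\ \text{ for all }(i,j)\in\Omega .$$

### Previous results

How many uniformly random entries are needed? For square matrices, Candès and Tao [2] showed that every method needs order $\mu rn\log n$. Following the work of Candès and Recht [1], these orders were shown to suffice.

| Source | Number of entries | Additional parameter |
|---|---|---|
| Candès–Tao [2] | $\mu_s^2\,rn\log^6n$ | strong incoherence $\mu_s$ |
| Gross [3], Recht [4] | $\max(\mu,\mu_1)\,rn\log^2n$ | $\mu_1=\frac{n_1n_2}{r}\max_{ij}(UV^\top)_{ij}^2$ |
| Chen [5] | $\mu rn\log^2n$ | none |
| Ding–Chen [6] | $\mu rn\log n\,\log(2\mu r)$ | none |

The Ding–Chen bound is the best I know of, although I could not run a literature search. It matches the lower bound only when $\mu r$ is bounded. It is of order $\mu rn\log^2 n$ once $\mu r$ is a power of $n$.

Keshavan, Montanari and Oh [7] reach order $rn\log n$ by a different algorithm when $r=O(\log n)$ and the incoherence and condition number are bounded. For nonuniform sampling of square matrices, Chen, Bhojanapalli, Sanghavi and Ward [8] require observation probabilities $p_{ij}\gtrsim(\ell_i+\ell'_j)\log^2n$, together with an inverse-polynomial lower bound on every $p_{ij}$.

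### New results

**Theorem 1.** There is an absolute constant $C$ with the following property. Let $M$ be any nonzero matrix and let $0<\delta<1$. Suppose the entries are observed independently, with probabilities
$$p_{ij}\ge\min\{1,\ C(\ell_i+\ell_j')\log(n/\delta)\}.$$
Then the observed set recovers $M$ with probability at least $1-\delta$.

Since $\sum_{ij}(\ell_i+\ell'_j)=rn$, an expected $Cr n\log(n/\delta)$ entries sampled in this way suffice for any rank-$r$ matrix. For uniform sampling we obtain the following.

**Corollary 2.** Let $M$ be μ-incoherent. Then $\Omega$ recovers $M$ with probability at least $1-\delta$ in each of these models:

* (a) entries are observed independently with probability $p\ge\min\{1,\ C\mu rn\log(n/\delta)/(n_1n_2)\}$;
* (b) $\Omega$ is a uniformly random set of $m\ge 2C\mu rn\log(2n/\delta)$ entries.

This closes the gap with the lower bound, simultaneously in $\mu$, $r$, $n$ and $\delta$ (Section 6). Section 7 also removes a logarithm from Gross's theorem on general operator bases.

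### The idea and related work

Zhong [9] analyzes a random linear system through an iteration that reuses the same randomness at every step. Two devices give coordinatewise control:

1. Auxiliary iterates leave out the piece of randomness that is about to act.
2. Contraction is measured in an $\ell^p$ norm with a free exponent, and geometric decay absorbs the cost $n^{1/p}$ of changing norms.

In [9], and later in [6], one must show that the true iterate stays close to its leave-one-out copies. A dual certificate only has to exist, so we can instead *define* the iteration by leaving one out. Each sample acts on the iterate computed without it, recursively.

The $k$-th iterate is then a U-statistic of order $k$. By Hoeffding's averaging argument [10], its moments are at most those of $k$ steps of Gross's golfing scheme [3] with independent blocks of size $m/k$. Such blocks are too small to give contraction with high probability. They do give contraction in $q$-th moment for $q\asymp(\log n)/k$. Changing norms then costs $n^{O(1/q)}=e^{O(k)}$, which $k$ contractions absorb.

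Ordinary golfing must use one partition of the samples for all its steps. Here each term is analyzed with its own partition and its own exponent, and this saves the logarithm. Our weighted norms are moment versions of those in [5, 8], and the final duality argument follows [3, 4].

## 2. Notation and standard tools

We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_F$ for the Frobenius norm and $\langle\cdot,\cdot\rangle$ for the trace inner product. Entries are indexed by $\alpha=(i,j)$ and $\beta=(u,v)$, and $E_\alpha$ is the corresponding matrix unit. All constants $c,c',C_0,C_1,\dots$ are absolute.

Put $W=UV^\top$, $\Pi=UU^\top$ and $\Pi'=VV^\top$. Define complementary orthogonal projections
$$PX=\Pi X+X\Pi'-\Pi X\Pi',\qquad P^\perp X=(I-\Pi)X(I-\Pi').$$
For every $H$,
$$\|M+H\|_*\ge\|M\|_*+\langle W,H\rangle+\|P^\perp H\|_*. \tag{1}$$
Indeed, choose $W'=P^\perp W'$ with $\|W'\|\le1$ and $\langle W',H\rangle=\|P^\perp H\|_*$. Then $\|W+W'\|\le 1$, and pairing $W+W'$ with $M+H$ gives (1).

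We use three published inequalities.

**Rosenthal–Pinelis** [11, Theorem 4.1]. For independent centered random vectors $\xi_s$ in a Euclidean space and real $q\ge2$,
$$\Big(\mathbb E\Big\|\sum_s\xi_s\Big\|_2^q\Big)^{1/q}\le c\sqrt q\Big(\sum_s\mathbb E\|\xi_s\|_2^2\Big)^{1/2}+cq\Big(\sum_s\mathbb E\|\xi_s\|_2^q\Big)^{1/q}. \tag{2}$$

**Matrix Bernstein** [12, Theorem 1.6]. Let $X_s$ be independent centered $n_1\times n_2$ matrices with $\|X_s\|\le\rho$. Suppose $\sum\mathbb EX_sX_s^*$ and $\sum\mathbb EX_s^*X_s$ have norm at most $\sigma^2$. Then
$$\mathbb P\Big(\Big\|\sum_s X_s\Big\|\ge x\Big)\le n\exp\Big(-\frac{x^2/2}{\sigma^2+\rho x/3}\Big).$$
Integrating the tail gives, for $q\ge2$,
$$\Big(\mathbb E\Big\|\sum_sX_s\Big\|^q\Big)^{1/q}\le c\big(\sigma\sqrt{q+\log n}+\rho\,(q+\log n)\big). \tag{3}$$

**Matrix Chernoff** [12, Theorem 1.1]. Let $A_s$ be independent positive semidefinite operators in dimension $D$, with $\|A_s\|\le\rho$ and $\sum\mathbb EA_s=I$. Then
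$$\mathbb P\Big(\lambda_{\min}\Big(\sum_s A_s\Big)\le\tfrac12\Big)\le D\,e^{-1/(8\rho)}. \tag{4}$$

### The sampling model

Fix numbers $a_i,b_j\in(0,1]$ with $a_i\ge\ell_i$ and $b_j\ge\ell_j'$. For $\alpha=(i,j)$ set
$$d_\alpha=a_i+b_j,\qquad g_\alpha=\sqrt{a_ib_j},\qquad \Lambda=\sum_\alpha d_\alpha\ge rn .$$
Note that
$$\|PE_\alpha\|_F^2=\ell_i+\ell'_j-\ell_i\ell'_j\le d_\alpha. \tag{5}$$

Let $\omega_1,\dots,\omega_m$ be independent entries with $\mathbb P(\omega_s=\alpha)=d_\alpha/\Lambda$. The main work is to prove the following statement.

**Proposition 3.** There is an absolute constant $C_0\ge24$ such that, if $L\ge\log n$ is an integer and $m\ge C_0\Lambda L$, then $\Omega=\{\omega_1,\dots,\omega_m\}$ recovers $M$ with probability at least $1-3e^{-L}$.

For $s\in[m]$ and nonempty $B\subseteq[m]$, define operators on matrices by
$$R_sZ=\frac{\Lambda}{d_{\omega_s}}Z_{\omega_s}E_{\omega_s},\qquad \Delta_s=I-R_s,\qquad \Delta_B=\frac1{|B|}\sum_{s\in B}\Delta_s .$$
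Each $R_s$ is positive semidefinite, and $\mathbb ER_s=I$.

## 3. The leave-one-out certificate

For $S\subseteq[m]$, put $Z_0^S=W$. For $1\le k\le|S|$, define recursively
$$G_k^S=\frac1{|S|}\sum_{s\in S}\Delta_s\,Z_{k-1}^{S\setminus\{s\}},\qquad Z_k^S=PG_k^S .$$
We omit the superscript when $S=[m]$. Unrolling the recursion gives
$$G_k^S=\operatorname*{avg}_{\substack{s_1,\dots,s_k\in S\\ \text{distinct}}}\ \Delta_{s_k}(P\Delta_{s_{k-1}})\cdots(P\Delta_{s_1})W . \tag{6}$$
The labels $s_1,\dots,s_k$ are distinct, but the sampled entries may coincide.

For $L\le m$, our certificate is
$$Y=\sum_{k=1}^L\frac1m\sum_{s=1}^mR_s\,Z_{k-1}^{[m]\setminus\{s\}} .$$

**Lemma 4.** The matrix $Y$ is supported on $\Omega$, and
$$W-PY=PG_L,\qquad P^\perp Y=-\sum_{k=1}^LP^\perp G_k .$$

*Proof.* The range of $R_s$ is spanned by $E_{\omega_s}$, which gives the support claim.

Choose $s$ uniformly, and then choose a uniform ordered tuple of $k-1$ distinct labels avoiding $s$. By symmetry, the tuple is uniform among all ordered tuples of $k-1$ distinct labels. Hence (6) gives
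$$\frac1m\sum_sZ_{k-1}^{[m]\setminus\{s\}}=Z_{k-1},$$
which is also true for $k=1$. Since $R_s=I-\Delta_s$, we get
$$Y=\sum_{k=1}^L(Z_{k-1}-G_k).$$
Applying $P$ makes this sum telescope to $W-Z_L$. Applying $P^\perp$ annihilates each $Z_{k-1}$. ∎

**Lemma 5.** Let $B_1,\dots,B_k$ be any fixed disjoint nonempty subsets of $[m]$. For every $q\ge1$,
$$\mathbb E\|G_k\|^q\le\mathbb E\big\|\Delta_{B_k}(P\Delta_{B_{k-1}})\cdots(P\Delta_{B_1})W\big\|^q .$$

*Proof.* For a permutation $\tau$ of $[m]$, let $G^\tau$ be the matrix on the right with each $B_j$ replaced by $\tau(B_j)$. By multilinearity, $G^\tau$ is the average of the products in (6) over the tuples $(\tau(s_1),\dots,\tau(s_k))$ with $s_j\in B_j$.

When $\tau$ is uniform, each such tuple is uniform among ordered tuples of distinct labels. Thus $G_k=\frac1{m!}\sum_\tau G^\tau$. All the $G^\tau$ have the same law, and $\|\cdot\|^q$ is convex. ∎

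## 4. Contraction in moments

For a random matrix $Z$, call $y_\alpha=Z_\alpha/g_\alpha$ its *normalized entries*. For real $q\ge2$, let $\Phi_q(Z)$ be the least $\Phi\ge0$ such that, for all $i$ and $j$,
$$\mathbb E|y_{ij}|^q\le\Phi^q, \tag{7a}$$
$$\mathbb E\sum_vb_v|y_{iv}|^q\le\Phi^q,\qquad \mathbb E\sum_ua_u|y_{uj}|^q\le\Phi^q, \tag{7b}$$
$$\mathbb E\Big(\sum_vb_vy_{iv}^2\Big)^{q/2}\le\Phi^q,\qquad \mathbb E\Big(\sum_ua_uy_{uj}^2\Big)^{q/2}\le\Phi^q. \tag{7c}$$
The maximum over $i,j$ is taken outside the expectation. This is why no factor depending on the dimension will appear in Lemma 7.

For $Z=W$, Cauchy–Schwarz gives $|y_{ij}|\le1$. Also $\sum_vb_vy_{iv}^2=\ell_i/a_i\le1$, and likewise for columns. Therefore
$$\Phi_q(W)\le1\qquad\text{for all }q\ge2. \tag{8}$$

In normalized coordinates, the relevant kernel is
$$Q(\alpha,\beta)=\frac{g_\beta}{g_\alpha d_\beta}\langle E_\alpha,PE_\beta\rangle .$$

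**Lemma 6.** For all $\alpha$ and $\beta$,
$$|Q(\alpha,\beta)|\le2,\qquad \sum_\beta d_\beta Q(\alpha,\beta)^2\le9. \tag{9}$$
Moreover, put $\kappa_{iu}=\Pi_{iu}^2/a_i+\mathbf 1_{i=u}$. Then $\sum_u\kappa_{iu}\le2$, and for $\beta=(u,v)$,
$$d_\beta\sum_jb_j\,Q((i,j),\beta)^2\le\kappa_{iu}b_v. \tag{10}$$
The symmetric statement holds for columns.

*Proof.* Since $\Pi$ is an orthogonal projection, $\Pi_{iu}^2\le a_ia_u$ and $\sum_u\Pi_{iu}^2=\ell_i\le a_i$. The analogous bounds hold for $\Pi'$. In particular, $\sum_u\kappa_{iu}\le2$.

We have
$$\langle E_\alpha,PE_\beta\rangle=\Pi_{iu}\mathbf 1_{j=v}+\mathbf 1_{i=u}\Pi'_{jv}-\Pi_{iu}\Pi'_{jv}.$$
Split $Q=Q_1+Q_2-Q_3$ accordingly. Then
$$|Q_1|\le \frac{a_u}{d_\beta},\qquad |Q_2|\le \frac{b_v}{d_\beta},\qquad |Q_3|\le \frac{a_ub_v}{d_\beta}\le1,$$
so $|Q|\le2$. Next,
$$\sum_\beta d_\beta Q_1^2=\sum_u\frac{\Pi_{iu}^2}{a_i}\,\frac{a_u}{a_u+b_j}\le1,\qquad 
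\sum_\beta d_\beta Q_3^2=\sum_{u,v}\frac{\Pi_{iu}^2}{a_i}\,\frac{(\Pi'_{jv})^2}{b_j}\,\frac{a_ub_v}{a_u+b_v}\le1 .$$
The term $Q_2$ is symmetric to $Q_1$. The triangle inequality now gives (9).

Row $i$ of $PE_\beta$ is $\Pi_{iu}\mathbf e_v^\top(I-\Pi')+\mathbf 1_{i=u}\mathbf e_v^\top\Pi'$. The two summands are orthogonal, so its squared length is at most $\Pi_{iu}^2+\mathbf 1_{i=u}b_v$. Hence the left side of (10) is at most
$$\frac{a_ub_v}{a_id_\beta}\big(\Pi_{iu}^2+\mathbf 1_{i=u}b_v\big)\le\kappa_{iu}b_v,$$
because $a_u\le d_\beta$ and $b_v\le d_\beta$. ∎

In the next two lemmas, $B\subseteq[m]$ is a fixed nonempty set, $t=|B|/\Lambda$, and $Z$ is a random matrix independent of $(\omega_s)_{s\in B}$.

**Lemma 7 (contraction).** If $2\le q\le t$, then
$$\Phi_q(P\Delta_BZ)\le C_1\sqrt{q/t}\ \Phi_q(Z).$$

*Proof.* By homogeneity, assume $\Phi_q(Z)=1$.

For deterministic vectors $x_\beta$ and any $w>0$,
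$$\sum_{s\in B}\mathbb E\|x_{\omega_s}/t\|_2^w=t^{1-w}\sum_\beta d_\beta\|x_\beta\|_2^w .$$
Centering increases an $L^w$ norm, $w\ge1$, by a factor of at most 2. Also, since $2\le q\le t$,
$$q^qt^{1-q}=q(q/t)^{q-1}\le2^q(q/t)^{q/2}.$$
So (2) yields, with $\theta=c'\sqrt{q/t}$,
$$\mathbb E\Big\|\frac1t\sum_{s\in B}(x_{\omega_s}-\mathbb Ex_{\omega_s})\Big\|_2^q\le\theta^q\Big[\Big(\sum_\beta d_\beta\|x_\beta\|_2^2\Big)^{q/2}+\sum_\beta d_\beta\|x_\beta\|_2^q\Big]. \tag{11}$$

The normalized entries of $P\Delta_BZ$ are
$$y'_\alpha=-\frac1t\sum_{s\in B}\Big(Q(\alpha,\omega_s)y_{\omega_s}-\mathbb E\big[Q(\alpha,\omega_s)y_{\omega_s}\,\big|\,Z\big]\Big).$$
We apply (11) conditionally on $Z$ to bound each quantity in (7).

*Entries.* Take $x_\beta=Q(\alpha,\beta)y_\beta$. Hölder's inequality and (9) give
$$\Big(\sum_\beta d_\beta Q^2y_\beta^2\Big)^{q/2}\le3^{q-2}\sum_\beta d_\beta Q^2|y_\beta|^q,\qquad \sum_\beta d_\beta|Qy_\beta|^q\le2^{q-2}\sum_\beta d_\beta Q^2|y_\beta|^q .$$
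Therefore
$$\mathbb E|y'_\alpha|^q\le(3\theta)^q\sum_\beta d_\beta Q(\alpha,\beta)^2\,\mathbb E|y_\beta|^q. \tag{12}$$
By (9) and (7a), this is at most $9(3\theta)^q$.

*Row sums of $q$-th powers.* Multiply (12), for $\alpha=(i,j)$, by $b_j$ and sum over $j$. By (10) and (7b),
$$\mathbb E\sum_jb_j|y'_{ij}|^q\le(3\theta)^q\sum_u\kappa_{iu}\,\mathbb E\sum_vb_v|y_{uv}|^q\le2(3\theta)^q .$$

*Row sums of squares.* Fix $i$ and take the vectors $x_\beta=\big(\sqrt{b_j}\,Q((i,j),\beta)\,y_\beta\big)_{j}$. By (10),
$$d_\beta\|x_\beta\|_2^2\le\kappa_{iu}b_vy_\beta^2,\qquad\text{and hence}\qquad\|x_\beta\|_2^2\le2y_\beta^2 .$$
Minkowski's inequality in $L^{q/2}$ and (7c) give
$$\mathbb E\Big(\sum_\beta d_\beta\|x_\beta\|_2^2\Big)^{q/2}\le\mathbb E\Big(\sum_u\kappa_{iu}\sum_vb_vy_{uv}^2\Big)^{q/2}\le2^{q/2}.$$
By (7b),
$$\mathbb E\sum_\beta d_\beta\|x_\beta\|_2^q\le2^{q/2-1}\sum_u\kappa_{iu}\,\mathbb E\sum_vb_v|y_{uv}|^q\le2^{q/2}.$$
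Thus (11) gives $\mathbb E\big(\sum_jb_j(y'_{ij})^2\big)^{q/2}\le2^{1+q/2}\theta^q$.

Columns are handled symmetrically. Since $q\ge2$, all these bounds are at most $(9\theta)^q$. ∎

**Lemma 8 (passing to the operator norm).** If $L\ge\log n$ and $2\le q\le2L$, then
$$\big(\mathbb E\|\Delta_BZ\|^q\big)^{1/q}\le C_2\,n^{2/q}\big(\sqrt{L/t}+L/t\big)\,\Phi_q(Z).$$

*Proof.* Let $A_\infty=\max_\alpha|y_\alpha|$. Let $A_2^2$ be the largest of the $n$ sums $\sum_vb_vy_{iv}^2$ and $\sum_ua_uy_{uj}^2$. Bounding maxima by sums in (7a) and (7c) gives
$$\mathbb EA_\infty^q\le n^2\,\Phi_q(Z)^q,\qquad\mathbb EA_2^q\le n^2\,\Phi_q(Z)^q. \tag{13}$$

Condition on $Z$. Then $\Delta_BZ=-\sum_{s\in B}(X_s-\mathbb EX_s)$, where
$$X_s=\frac{Z_{\omega_s}}{t\,d_{\omega_s}}E_{\omega_s}.$$
Since $g_\alpha\le d_\alpha/2$, we have $\|X_s-\mathbb EX_s\|\le A_\infty/t$. The matrix $\sum_s\mathbb EX_sX_s^\top$ is diagonal, with $i$-th entry
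$$\frac1t\sum_v\frac{a_ib_v}{a_i+b_v}\,y_{iv}^2\le \frac{A_2^2}t .$$
The same bound holds for $\sum_s\mathbb EX_s^\top X_s$. Centering decreases both matrices in the semidefinite order.

Apply (3) with $\rho=A_\infty/t$ and $\sigma=A_2/\sqrt t$, noting that $q+\log n\le3L$. Then take the $L^q$ norm over $Z$ and use (13). ∎

## 5. Proofs of the main results

### Proof of Proposition 3

**Step 1: the matrices $G_k$ decay geometrically.** Put $\varepsilon=2/\sqrt{C_0}\le1$. Fix $1\le k\le L$, and choose
$$q=2L/k\in[2,2L].$$
Take $k$ disjoint blocks of size $\lfloor m/k\rfloor\ge m/(2k)$. For each block, $t\ge C_0L/(2k)=q/\varepsilon^2$. Consequently
$$\sqrt{q/t}\le\varepsilon,\qquad\sqrt{L/t}+L/t\le2k\varepsilon,\qquad n^{2/q}=n^{k/L}\le e^k .$$

Apply Lemma 5 with these blocks. Starting from (8), apply Lemma 7 to each of the first $k-1$ blocks, and Lemma 8 to the last. The independence hypothesis holds each time because the blocks are disjoint. We obtain
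$$\big(\mathbb E\|G_k\|^q\big)^{1/q}\le C_2\,e^k\,2k\varepsilon\,(C_1\varepsilon)^{k-1}\le(C_3\varepsilon)^k,$$
where $C_3=2e\max(C_1,C_2)$.

Fix $C_0\ge24$ so large that $C_3\varepsilon\le e^{-4}$. Markov's inequality gives
$$\mathbb P\big(\|G_k\|>e^{-3k}\big)\le e^{-kq}=e^{-2L}.$$
So, outside an event of probability at most $Le^{-2L}\le e^{-L}$, we have $\|G_k\|\le e^{-3k}$ for all $k\le L$. Lemma 4 then gives
$$\|P^\perp Y\|\le\sum_{k\ge1}e^{-3k}<\frac1{10},\qquad\|W-PY\|_F\le\sqrt n\,\|G_L\|\le e^{-5L/2}. \tag{14}$$

**Step 2: matrices that vanish on $\Omega$.** Let $R=\frac1m\sum_sR_s$. On the range of $P$, the operators $PR_sP/m$ are positive semidefinite, and their expectations sum to the identity. By (5), their norms are at most $\Lambda/m$. So (4) shows that $PRP\succeq P/2$, except with probability at most
$$n^2e^{-C_0L/8}\le e^{-L}.$$
Also $\mathbb E\|R\|\le\mathbb E\operatorname{tr}R=n_1n_2\le e^{2L}$. Hence $\|R\|\le e^{3L}$, except with probability at most $e^{-L}$.

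Suppose both bounds hold and $H$ vanishes on $\Omega$. Then $R^{1/2}H=0$, so
$$\|PH\|_F\le\sqrt2\,\|R^{1/2}PH\|_F=\sqrt2\,\|R^{1/2}P^\perp H\|_F\le\sqrt2\,e^{3L/2}\|P^\perp H\|_* . \tag{15}$$
In particular, $H\neq0$ implies $P^\perp H\ne0$.

**Step 3: uniqueness.** With probability at least $1-3e^{-L}$, both (14) and (15) hold. Let $H\ne0$ vanish on $\Omega$. Since $\langle Y,H\rangle=0$,
$$\langle W,H\rangle=\langle W-PY,PH\rangle-\langle P^\perp Y,P^\perp H\rangle\ge-\Big(\sqrt2\,e^{-L}+\frac1{10}\Big)\|P^\perp H\|_* .$$
As $L\ge1$, the bracket is less than $2/3$. By (1),
$$\|M+H\|_*\ge\|M\|_*+\tfrac13\|P^\perp H\|_*>\|M\|_*. \qquad∎$$

### Proof of Theorem 1

Recovery is monotone: if $\Omega$ recovers $M$, so does every superset of $\Omega$.

Take $L=\lceil\log(4n/\delta)\rceil\le5\log(n/\delta)$ and $m=\lceil C_0\Lambda L\rceil\le 2C_0\Lambda L$. Draw a Poisson number of samples, with mean $2m$, independently from the law $d_\alpha/\Lambda$. Fewer than $m$ are drawn with probability at most $e^{-m/4}\le e^{-L}$. By Proposition 3 and monotonicity, the sampled set recovers $M$ with probability at least $1-4e^{-L}\ge1-\delta$.

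By Poisson splitting, the entries belong to this set independently, with probabilities
$$1-e^{-2md_\alpha/\Lambda}\le\min\{1,\ C(a_i+b_j)\log(n/\delta)\},\qquad C=20C_0 .$$
By monotonicity, independent sampling with the probabilities on the right also succeeds with probability at least $1-\delta$.

Now take $a_i=\max(\ell_i,\eta)$ and $b_j=\max(\ell'_j,\eta)$, and let $\eta\downarrow0$. For fixed $M$, the success probability is a polynomial in the observation probabilities, so the bound passes to the limit. Monotonicity extends it to all larger $p_{ij}$. ∎

### Proof of Corollary 2

Part (a) follows from $\ell_i+\ell'_j\le\mu rn/(n_1n_2)$.

For (b), let $f(m)$ be the failure probability for a uniform set of size $m$. It is nonincreasing in $m$. Independent sampling with $p=m/(2n_1n_2)$ fails with probability at most $\delta/2$, by (a). By Markov's inequality, it produces at most $m$ entries with probability at least $1/2$. Given its size, the sampled set is uniform. Hence $f(m)/2\le\delta/2$. ∎

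## 6. Optimality

The following lower bound is essentially that of Candès and Tao [2]. We include it to show that the parameters match.

**Proposition 9.** Let $n_1\ge n_2$, $\mu\ge1$ and $0<\delta\le1/8$. Suppose $n_1/r$ and $h=n_2/(\mu r)$ are integers, and entries are observed independently with probability $p$. If some method recovers each μ-incoherent rank-$r$ matrix with probability at least $1-\delta$, then
$$p\ge\frac12\min\Big\{1,\ \frac{\mu r}{n_2}\log\frac{n_1}{4\delta}\Big\}.$$

*Proof.* Partition the rows into equal sets $I_1,\dots,I_r$, and choose disjoint column sets $J_1,\dots,J_r$ of size $h$. Take independent uniform signs $\sigma_i$. Put $M_{ij}=\sigma_i$ on $\bigcup_k I_k\times J_k$, and $M_{ij}=0$ elsewhere. This matrix has rank $r$, with $\ell_i=r/n_1$ and $\ell'_j\le1/h$, so it is μ-incoherent.

Each row independently has none of its nonzero entries observed with probability $x=(1-p)^h$. If this happens for some row, its sign is independent of the data, and the method fails with conditional probability at least $1/2$. Hence
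$$e^{-n_1x}\ge(1-x)^{n_1}\ge1-2\delta\ge e^{-4\delta}.$$
So $x\le4\delta/n_1$, that is, $p\ge1-\exp\big(-h^{-1}\log\frac{n_1}{4\delta}\big)$. Finally, $1-e^{-z}\ge\frac12\min(1,z)$ for $z\ge0$. ∎

In this range, $n/(n_1n_2)\le2/n_2$ and $\log(n/\delta)\le4\log\frac{n_1}{4\delta}$. Corollary 2(a) and Proposition 9 therefore agree up to an absolute constant.

## 7. General operator bases

Let $(F_\alpha)$ be an orthonormal basis of the real space of Hermitian $N\times N$ matrices. Let $M$ be Hermitian of rank $r\ge1$, and put $W=\operatorname{sgn}M$. Define $P$ as before, with $\Pi=\Pi'$ the projection onto the range of $M$. Assume Gross's coherence conditions
$$\|PF_\alpha\|_F^2\le\frac{2\nu r}N,\qquad\langle F_\alpha,W\rangle^2\le\frac{\nu r}{N^2}\qquad\text{for all }\alpha. \tag{16}$$
Parseval's identity forces $\nu\ge1$. Under (16), Gross [3] proved recovery from $O(\nu rN\log^2N)$ random coefficients.

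**Theorem 10.** Assume (16), and observe $\langle F_\alpha,M\rangle$ for $m\ge C_4\nu rN\log(2N/\delta)$ independent uniform indices $\alpha$. With probability at least $1-\delta$, $M$ is the unique Hermitian matrix of least nuclear norm with these coefficients.

*Proof.* Replace $E_\alpha$ by $F_\alpha$ and $Z_\alpha$ by $\langle F_\alpha,Z\rangle$. Set
$$n=2N,\qquad d_\alpha=d=\frac{2\nu r}N,\qquad g_\alpha=g=\frac{\sqrt{\nu r}}N,\qquad\Lambda=2\nu rN .$$
Define $\Phi_q$ using only the coefficient condition (7a). Inequality (1) and Lemmas 4 and 5 are unchanged, while (5) and (8) follow from (16).

Now $Q(\alpha,\beta)=\langle F_\alpha,PF_\beta\rangle/d$. By (16), $|Q|\le1$ and $\sum_\beta d\,Q(\alpha,\beta)^2\le1$. The "Entries" part of Lemma 7 used only (9) and (7a), so Lemma 7 holds.

In Lemma 8 we still have $\|X_s-\mathbb EX_s\|\le A_\infty/t$, because $g\le d/2$ and $\|F_\alpha\|\le1$. The sum $\sum_\alpha F_\alpha^2$ does not depend on the orthonormal basis, and the standard basis shows that it equals $NI$. Therefore
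$$\sum_{s\in B}\mathbb E[X_s^2\mid Z]=\frac1{td}\sum_\alpha Z_\alpha^2F_\alpha^2\preceq\frac{g^2NA_\infty^2}{td}\,I=\frac{A_\infty^2}{2t}\,I .$$
So Lemma 8 holds, with $A_\infty$ in place of $A_2$.

The proof of Proposition 3 uses only these facts and applies unchanged. Take $L=\lceil\log(3n/\delta)\rceil$. ∎

## References

1. E. Candès, B. Recht. Exact matrix completion via convex optimization. *Found. Comput. Math.* 9 (2009).
2. E. Candès, T. Tao. The power of convex relaxation: near-optimal matrix completion. *IEEE Trans. Inform. Theory* 56 (2010).
3. D. Gross. Recovering low-rank matrices from few coefficients in any basis. *IEEE Trans. Inform. Theory* 57 (2011).
4. B. Recht. A simpler approach to matrix completion. *J. Mach. Learn. Res.* 12 (2011).
5. Y. Chen. Incoherence-optimal matrix completion. *IEEE Trans. Inform. Theory* 61 (2015).
6. L. Ding, Y. Chen. Leave-one-out approach for matrix completion: primal and dual analysis. *IEEE Trans. Inform. Theory* 66 (2020).
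7. R. Keshavan, A. Montanari, S. Oh. Matrix completion from a few entries. *IEEE Trans. Inform. Theory* 56 (2010).
8. Y. Chen, S. Bhojanapalli, S. Sanghavi, R. Ward. Completing any low-rank matrix, provably. *J. Mach. Learn. Res.* 16 (2015).
9. Y. Zhong. Eigenvector under random perturbation: a nonasymptotic Rayleigh–Schrödinger theory. arXiv (2017).
10. W. Hoeffding. Probability inequalities for sums of bounded random variables. *J. Amer. Statist. Assoc.* 58 (1963).
11. I. Pinelis. Optimum bounds for the distributions of martingales in Banach spaces. *Ann. Probab.* 22 (1994).
12. J. Tropp. User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.* 12 (2012).
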